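\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\PN}{\mathcal P_N}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\title[Absence of boundary blow-up in nonconvex domains]{Absence of Boundary Blow-up for the Supercritical Semilinear Heat Equation in Nonconvex Domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the blow-up set of the Dirichlet problem for $u_t=\Delta u+|u|^{p-1}u$ on a bounded $C^2$ domain in $\mathbb R^N$, where $N\geq2$ and $p>1$. We prove that no boundary point is a blow-up point if
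\[
p\notin\Big\{\frac{k+2}{k-2}:k=3,\dots,N\Big\}.
\]
The domain need not be convex, the solution may change sign, and nothing is assumed about the blow-up rate. Some restriction on $p$ is necessary, because del Pino, Musso and Wei found boundary blow-up for $k=N-1$ and $N\geq7$. The result follows from an a priori bound near the boundary in terms of the energy level, valid also for global and stationary solutions. The proof combines localized Pohozaev and Nehari identities in similarity variables. They show, for every $p>1$, that the limiting profile at a boundary point vanishes, and Marstrand's density theorem excludes concentration of energy. At the remaining exponents we show that boundary blow-up is never of type I, and that at the Sobolev exponent it can occur at only finitely many points.
\end{abstract}

\maketitle

\section{Introduction and main results}
Let $\Omega\subset\R^N$ be a bounded $C^2$ domain, $N\geq2$, and let $p>1$. We are concerned with the problem
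\begin{equation}\label{eq:problem}
\begin{cases}
u_t=\Delta u+|u|^{p-1}u&\text{in }\Omega\times(0,T),\\
u=0&\text{on }\partial\Omega\times(0,T),\\
u(\cdot,0)=u_0\in L^\infty(\Omega).
\end{cases}
\end{equation}
A solution always means the maximal classical solution, and $T\leq\infty$ is its existence time. Put $\beta=1/(p-1)$ and $p_S=(N+2)/(N-2)$, with $p_S=\infty$ if $N=2$. When $T<\infty$, the blow-up set $\mathcal B(u)$ consists of the points $a\in\overline\Omega$ such that $|u(x_n,t_n)|\to\infty$ along some sequence $(x_n,t_n)\to(a,T)$. The blow-up is of type I if $(T-t)^\beta\|u(t)\|_{L^\infty}$ stays bounded, and of type II otherwise.

A basic question about $\mathcal B(u)$ is whether the boundary condition keeps it away from $\partial\Omega$. Friedman and McLeod \cite{FM} proved in 1985 that it does for positive solutions in convex domains. Their proof uses moving planes. Giga and Kohn \cite[Section 5]{GK89} used an energy method to exclude a boundary point about which $\Omega$ is strictly star-shaped, for subcritical $p$. For general domains the question has been studied since then; see \cite{FI} and \cite[Section 24]{QS}. Fujishima and Ishige \cite{FI} excluded boundary blow-up for subcritical type I solutions and for radial solutions in annuli. Subcritical blow-up is now known to be of type I in nonconvex domains, by Quittner \cite{Q} for positive solutions and by Miura, Takahashi and Zhanpeisov \cite{MTZ} in general. Thus the case $p<p_S$ is essentially understood.

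For $p>p_S$ type II blow-up exists, and the answer can be negative. Del Pino, Musso and Wei \cite{DMW} took $N\geq7$ and $p=(N+1)/(N-3)$ and constructed, in certain nonconvex domains, a positive solution that blows up along a circle contained in the boundary. To our knowledge, there was no supercritical exponent for which boundary blow-up had been excluded in general domains. Set
\[
\PN=\Big\{\frac{k+2}{k-2}:k\in\mathbb N,\ 3\leq k\leq N\Big\}.
\]
This is the set of Sobolev exponents of the dimensions not exceeding $N$. Theorem \ref{thm:main} excludes boundary blow-up for every $p\notin\PN$, in every bounded $C^2$ domain and for solutions of arbitrary sign. The phenomenon found in \cite{DMW} is therefore confined to at most $N-2$ exponents.

Our starting point is an idea of Tang and Lv \cite[Lemma 3.2 and Theorem 1.3]{TL}, who removed a star-shapedness assumption from an elliptic Hardy--Sobolev problem. They change the dilation field by a quadratic term adapted to the boundary and control the error away from the singular point by a separate rough bound. They then combine the Pohozaev and Nehari identities to obtain a positive quantity. We use this scheme twice in the similarity variables of Giga and Kohn \cite{GK87}. The first use shows that the weighted energy is almost monotone, with constants that depend on the solution only through its energy level. It leads to an $\varepsilon$-regularity criterion. Results of this kind are due to Giga and Kohn \cite{GK89} and Chou, Du and Zheng \cite{CDZ}, and to Miura and Takahashi \cite{MT} near nonconvex boundaries. We include proofs because we need the uniformity.

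The second use is the main new step. We take the Pohozaev identity for translation in the normal direction and the Nehari identity weighted by the distance to the tangent plane. Their combination has a sign for every $p>1$. It forces the limiting profile at a boundary point to vanish and confines any concentrated energy to the tangent plane. The computation is analogous to the vanishing of the Gaussian first moment of a self-shrinker in mean curvature flow \cite{CM}. The concentrated energy has positive and finite density in dimension
\begin{equation}\label{eq:m}
m=N-\frac{2(p+1)}{p-1}=N-2-4\beta,
\end{equation}
and $m$ is a nonnegative integer exactly when $p\in\PN$. We conclude with Marstrand's theorem. This way of excluding defect measures for supercritical equations is due to Wang and Wei \cite{WW}.

The energy
\[
J(v)=\frac12\int_\Omega|\nabla v|^2\dd x-\frac1{p+1}\int_\Omega|v|^{p+1}\dd x
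\]
is finite and nonincreasing along a solution for $0<t<T$.

\begin{theorem}\label{thm:main}
Suppose that $p>1$ and $p\notin\PN$. For every $A>0$ there are $\delta,C>0$, depending only on $\Omega$, $p$ and $A$, such that every solution of \eqref{eq:problem} with $\|u_0\|_{L^\infty}\leq A$ satisfies
\[
|u(x,t)|\leq C\qquad\text{if }\dist(x,\partial\Omega)<\delta\text{ and }0<t<T.
\]
In particular, if $T<\infty$, then $\mathcal B(u)$ is a compact subset of $\Omega$.
\end{theorem}

\begin{remark}
For $N=3$ the only exponent left out is $p=5$. In every dimension the theorem covers all $p>5$, and the Joseph--Lundgren exponent plays no role. By \cite{DMW}, the conclusion is false for $p=(N+1)/(N-3)\in\PN$ when $N\geq7$.
\end{remark}

Theorem \ref{thm:main} is deduced from the next estimate, in which only an upper bound for the energy is prescribed.

\begin{theorem}\label{thm:estimate}
Suppose that $p>1$ and $p\notin\PN$, and let $M\geq1$ and $0<\tau\leq1$. There are $\delta,C>0$, depending only on $\Omega,p,M,\tau$, with the following property. If a solution of \eqref{eq:problem} satisfies
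\begin{equation}\label{eq:level}
J(u(t))\leq M\qquad(0<t<T),
\end{equation}
then $|u(x,t)|\leq C$ whenever $\dist(x,\partial\Omega)<\delta$ and $\tau\leq t<T$.
\end{theorem}

\begin{corollary}\label{cor:elliptic}
Suppose that $p>1$ and $p\notin\PN$. For every $M$, the solutions $v\in H^1_0(\Omega)\cap L^\infty(\Omega)$ of $-\Delta v=|v|^{p-1}v$ with $J(v)\leq M$ are uniformly bounded in a fixed neighborhood of $\partial\Omega$.
\end{corollary}

The vanishing of the limiting profile does not depend on the exponent. It restricts the way in which boundary blow-up can occur when $p\in\PN$.

\begin{theorem}\label{thm:exceptional}
Suppose that $p\in\PN$, $T<\infty$ and $a\in\mathcal B(u)\cap\partial\Omega$. Extend $u$ by zero and put
\[
U(y,t)=(T-t)^\beta u(a+y\sqrt{T-t},t).
\]
\begin{enumerate}
\item[(i)] As $t\uparrow T$, $U(\cdot,t)\to0$ in $L^2(\R^N,e^{-|y|^2/4}\dd y)$.
\item[(ii)] There is $R>0$ such that $\limsup_{t\uparrow T}\sup_{|y|<R}|U(y,t)|=\infty$.
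\item[(iii)] If $p=p_S$, then $a$ is isolated in $\mathcal B(u)$. Hence $\mathcal B(u)\cap\partial\Omega$ is finite.
\end{enumerate}
\end{theorem}

\begin{remark}
By Theorems \ref{thm:main} and \ref{thm:exceptional}(ii), a type I solution does not blow up on the boundary for any $p>1$. We do not decide whether type II boundary blow-up occurs at the exponents of $\PN$ not covered by \cite{DMW}. In particular, this is left open for $p=p_S$.
\end{remark}

\section{Preliminaries}\label{sec:prelim}
We fix $p>1$, $M\geq1$ and $0<\tau\leq1$. In all the lemmas, solutions are assumed to satisfy \eqref{eq:level}, and $p$ may belong to $\PN$. The letters $c,C$ stand for positive constants that depend only on $\Omega,p,M,\tau$. Functions are extended by zero outside their domains, $\nu$ is the outer unit normal, and integrals without a domain are taken over $\R^N$. By standard parabolic theory (see \cite{QS}),
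\[
u\in C((0,T);W^{2,q}(\Omega))\cap C^1((0,T);H^1_0(\Omega))\qquad(1<q<\infty),
\]
which justifies the integrations by parts below.

A \emph{center} is a pair $(a,t_0)\in\R^N\times(0,\infty)$ with $t_0\leq T$. The associated similarity variables are
\[
y=\frac{x-a}{\sqrt{t_0-t}},\qquad s=-\log(t_0-t),\qquad w(y,s)=(t_0-t)^\beta u(x,t).
\]
With $\rho(y)=e^{-|y|^2/4}$ and $\Omega_s=e^{s/2}(\Omega-a)$, the function $w$ solves
\begin{equation}\label{eq:w}
\rho w_s=\diver(\rho\nabla w)-\beta\rho w+\rho|w|^{p-1}w\quad\text{in }\Omega_s
\end{equation}
for all $s>-\log t_0$. On $\partial\Omega_s$ we have $w=0$, $\nabla w=w_\nu\nu$ and $w_s=-\frac12(y\cdot\nu)w_\nu$. Let $\omega(y)=(1+|y|)^{-N-1}$ and
\[
e(w)=\frac12|\nabla w|^2+\frac\beta2w^2-\frac{|w|^{p+1}}{p+1},\qquad g(w)=|\nabla w|^2+w^2+|w|^{p+1}.
\]
We use the following functions of $s$:
\begin{gather*}
E=\int e(w)\rho\dd y,\qquad I=\int w^2\rho\dd y,\qquad D=\int w_s^2\rho\dd y,\\
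G=\int g(w)\rho\dd y,\qquad G^*=\int g(w)\rho^{1/2}\dd y,\qquad W=\int g(w)\omega\dd y.
\end{gather*}
The center is shown as a subscript when necessary. We first record the Nehari, Pohozaev and energy identities in localized form; compare \cite{GK87}.

\begin{lemma}\label{lem:identities}
For $\phi\in C^1(\R^N)$ and $Y\in C^1(\R^N,\R^N)$,
\begin{equation}\label{eq:nehari}
\int\big[(|\nabla w|^2+\beta w^2-|w|^{p+1})\phi+w\nabla w\cdot\nabla\phi\big]\rho\dd y=-\int ww_s\phi\rho\dd y,
\end{equation}
\begin{equation}\label{eq:pohozaev}
\begin{aligned}
&\int\Big[\Big(\diver Y-\frac{y\cdot Y}2\Big)e(w)-\sum_{i,j}\partial_iY_j\,\partial_iw\,\partial_jw\Big]\rho\dd y\\
&\qquad=\int w_s(Y\cdot\nabla w)\rho\dd y-\frac12\int_{\partial\Omega_s}(Y\cdot\nu)w_\nu^2\rho\dd S,
\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:energy}
\frac{\mathrm d}{\mathrm ds}\int\phi e(w)\rho\dd y
=-\int(\phi w_s^2+w_s\nabla w\cdot\nabla\phi)\rho\dd y-\frac14\int_{\partial\Omega_s}\phi\,(y\cdot\nu)w_\nu^2\rho\dd S.
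\end{equation}
\end{lemma}
\begin{proof}
Multiplying \eqref{eq:w} by $\phi w$ gives \eqref{eq:nehari}. Multiplying it by $Y\cdot\nabla w$ gives
\[
\int w_s(Y\cdot\nabla w)\rho\dd y=\int_{\partial\Omega_s}(Y\cdot\nu)w_\nu^2\rho\dd S
-\int_{\Omega_s}\Big(\sum_{i,j}\partial_iY_j\,\partial_iw\,\partial_jw+Y\cdot\nabla e(w)\Big)\rho\dd y.
\]
Since $e(w)=w_\nu^2/2$ on $\partial\Omega_s$, one more integration by parts yields \eqref{eq:pohozaev}. In \eqref{eq:energy} there are two boundary contributions. The boundary moves with normal velocity $y\cdot\nu/2$, which produces $\frac14\phi(y\cdot\nu)w_\nu^2\rho$. Integrating $\phi\rho\nabla w\cdot\nabla w_s$ by parts produces $\phi w_\nu w_s\rho=-\frac12\phi(y\cdot\nu)w_\nu^2\rho$. The interior terms follow from \eqref{eq:w}.
\end{proof}

The next bound is crude. It will be used far from the center, where the Gaussian weight compensates for it, and on one fixed time interval.

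\begin{lemma}\label{lem:rough}
If $t_0\geq\tau/4$ and $s>\log(4/\tau)$, then
\[
\int_s^{s+1}\!\!\int g(w)\dd y\dd\sigma\leq Ce^{(N/2+1+2\beta)s}.
\]
\end{lemma}
\begin{proof}
Let $z(t)=\int_\Omega u^2\dd x$. By \eqref{eq:level} and H\"older's inequality,
\begin{equation}\label{eq:z}
\frac12z'\geq-2M+\frac{p-1}{p+1}\int_\Omega|u|^{p+1}\dd x\geq-2M+cz^{(p+1)/2}.
\end{equation}
If $cz(t)^{(p+1)/2}\geq4M$, then this inequality persists and $z'\geq cz^{(p+1)/2}$ on $[t,t_0)$. As $z$ is finite on that interval, $z(t)\leq C(t_0-t)^{-2\beta}$. In the opposite case the same bound holds as long as $t_0-t\leq1$. We integrate the first inequality in \eqref{eq:z} and use \eqref{eq:level} for the gradient. This gives
\[
\int_{t_0-e^{-s}}^{t_0-e^{-s-1}}\!\!\int_\Omega(|\nabla u|^2+u^2+|u|^{p+1})\dd x\dd t\leq Ce^{2\beta s}.
\]
It remains to note that $|w|\leq|u|$, $|\nabla w|\leq|\nabla u|$ and $\dd y\dd\sigma=e^{(N/2+1)\sigma}\dd x\dd t$.
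\end{proof}

Apart from standard parabolic theory, the only external result we need is the following theorem of Marstrand \cite{Mar}; see \cite[Theorem 14.10]{Mat}.

\begin{theorem}[Marstrand]\label{thm:marstrand}
Let $\alpha>0$ and let $\mu$ be a Radon measure on $\R^N$. Suppose that $\lim_{r\downarrow0}r^{-\alpha}\mu(B_r(z))$ exists and lies in $(0,\infty)$ for all $z$ in a set of positive $\mu$-measure. Then $\alpha$ is an integer.
\end{theorem}

\section{Uniform energy estimates in similarity variables}
The boundary term in \eqref{eq:energy} has a sign when $\Omega$ is star-shaped about $a$. In general, the uniform exterior and interior ball conditions give, on $\partial\Omega_s$,
\begin{equation}\label{eq:geometry}
y\cdot\nu\geq-Ce^{-s/2}|y|^2\quad\text{if }a\in\overline\Omega,\qquad
|y\cdot\nu|\leq Ce^{-s/2}|y|^2\quad\text{if }a\in\partial\Omega.
\end{equation}
Fix $\mathbf n\in C_c^1(\R^N,\R^N)$ with $\mathbf n=\nu$ on $\partial\Omega$. By \eqref{eq:geometry}, the field $x-a+C|x-a|^2\mathbf n(x)$ never points into $\Omega$. It is a one-sided version of the tangent field in \cite{TL}, and it is also available for interior centers. The cost of the quadratic correction is measured by \eqref{eq:pohozaev}.

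\begin{lemma}\label{lem:boundary}
For $s\geq0$,
\[
\int_{\partial\Omega_s}(1+|y|^2)w_\nu^2\rho\dd S\leq C\Big(D+\int(1+|y|)^4g(w)\rho\dd y\Big)\leq C(D+W).
\]
\end{lemma}
\begin{proof}
Apply \eqref{eq:pohozaev} with $Y(y)=(1+|y|^2)\mathbf n(a+e^{-s/2}y)$. Then $Y\cdot\nu=1+|y|^2$ on $\partial\Omega_s$, and $|Y|+|\nabla Y|\leq C(1+|y|)^2$. The assertion follows from $|e(w)|\leq Cg(w)$ and Young's inequality.
\end{proof}

\begin{lemma}\label{lem:monotone}
There is $s_0$, depending only on $\Omega,p,M,\tau$, with the following property. For every center with $a\in\overline\Omega$ and $t_0\geq\tau/4$, there is a nonincreasing function $H$ on $[s_0,\infty)$ such that
\begin{equation}\label{eq:H}
0\leq H\leq C,\qquad |H-E|\leq Ce^{-s/4},\qquad I^{(p+1)/2}\leq CH.
\end{equation}
Moreover,
\begin{equation}\label{eq:integrals}
\int_{s_0}^\infty D\dd\sigma\leq C,\qquad \int_s^{s+1}W\dd\sigma\leq C\quad(s\geq s_0).
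\end{equation}
\end{lemma}
\begin{proof}
Let $s>\log(4/\tau)$. By \eqref{eq:energy} with $\phi=1$, \eqref{eq:geometry} and Lemma \ref{lem:boundary},
\[
E'\leq-D+Ce^{-s/2}\Big(D+\int(1+|y|)^4g(w)\rho\dd y\Big).
\]
For $|y|\leq e^{s/16}$ we have $(1+|y|)^4\leq16e^{s/4}$. For $|y|>e^{s/16}$ we have $(1+|y|)^4\rho\leq C\exp(-e^{s/8}/8)$. Hence
\begin{equation}\label{eq:Eprime}
E'\leq-D+Ce^{-s/4}(D+G)+C\exp(-e^{s/8}/8)\int g(w)\dd y.
\end{equation}

We next bound $G$ in terms of the level $E$. Put $\theta=(p+3)/2\in(2,p+1)$. By \eqref{eq:nehari} with $\phi=1$, there is $c_0>0$ such that
\begin{align*}
\theta E+\int ww_s\rho\dd y
&=\Big(\frac\theta2-1\Big)\int(|\nabla w|^2+\beta w^2)\rho\dd y+\Big(1-\frac\theta{p+1}\Big)\int|w|^{p+1}\rho\dd y\\
&\geq2c_0G.
\end{align*}
Since $ww_s\leq w_s^2+c_0|w|^{p+1}+C$, it follows that
\begin{equation}\label{eq:coercive}
c_0G\leq\theta E+D+C.
\end{equation}
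We insert \eqref{eq:coercive} into \eqref{eq:Eprime} and apply Lemma \ref{lem:rough} to the last term. We obtain constants $K>0$ and $s_1>\log(4/\tau)$, independent of the solution and the center, and a continuous function $F\geq0$ such that
\[
E'\leq-\frac14D+Ke^{-s/4}E+F,\qquad \int_s^\infty F\dd\sigma\leq Ce^{-s/4}\qquad(s\geq s_1).
\]
Increase $s_1$ so that $\zeta(s):=\exp(4Ke^{-s/4})\in[1,2]$ for $s\geq s_1$, and define
\[
H(s)=\zeta(s)E(s)+2\int_s^\infty F\dd\sigma.
\]
Then $H'\leq-D/4$ on $[s_1,\infty)$.

To prove the lower bound, fix $s\geq s_1$ and put $h=\max\{H(s),H(s)/2\}$. On $[s,\infty)$ we have $\zeta E\leq H(s)$, and so $E\leq h$. On the same interval, \eqref{eq:nehari} and H\"older's inequality give
\[
\frac12I'=-2E+\frac{p-1}{p+1}\int|w|^{p+1}\rho\dd y\geq-2h+cI^{(p+1)/2}.
\]
If $cI(s)^{(p+1)/2}>2h$, then $I$ becomes infinite in finite time, which is impossible. Thus $cI(s)^{(p+1)/2}\leq2h$. This shows both that $H(s)\geq0$ and that $I(s)^{(p+1)/2}\leq CH(s)$.

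Set $s_0=s_1+1$. By monotonicity and Lemma \ref{lem:rough}, $H(s_0)\leq\int_{s_1}^{s_0}H\dd\sigma\leq C$. Hence $|E|\leq C$ on $[s_0,\infty)$, and \eqref{eq:H} follows. The first bound in \eqref{eq:integrals} follows from $H'\leq-D/4$. Together with \eqref{eq:coercive}, it gives $\int_s^{s+1}G\dd\sigma\leq C$ for $s\geq s_0$.

Finally, let $r=e^{-s/2}$, let $\{b_j\}$ be a maximal $r$-separated subset of $\overline\Omega$, and put $z_j=(b_j-a)/r$. The balls $B_r(b_j)$ cover $\Omega$. At a time $\sigma\in[s,s+1]$, the ball $B_r(b_j)$ corresponds to a ball in the variable $y$ of radius at most $2$ about $e^{(\sigma-s)/2}z_j$. Therefore
\[
W_{a,t_0}(\sigma)\leq C\sum_j\omega(z_j)\,G_{b_j,t_0}(\sigma).
\]
The points $z_j$ are $1$-separated, so $\sum_j\omega(z_j)\leq C$. Integration in $\sigma$ completes the proof.
\end{proof}

\begin{lemma}\label{lem:epsilon}
There are $\varepsilon_0>0$ and $s_*\geq s_0$, depending only on $\Omega,p,M,\tau$, with the following property. Let $(a,t_0)$ be a center with $a\in\R^N$ and $t_0\geq\tau/2$. If $G^*_{a,t_0}(\bar s)\leq\varepsilon_0$ for some $\bar s\geq s_*$, then, with $r=e^{-\bar s/2}$,
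\[
|u|\leq(8/r)^{2\beta}\quad\text{in }\overline B_{r/4}(a)\times[t_0-r^2/16,t_0).
\]
\end{lemma}
\begin{proof}
Put $\eta=r/2$ and $\bar t=t_0-r^2$. Let $b\in\overline\Omega\cap\overline B_\eta(a)$ and $t_1\in[t_0-\eta^2,t_0)$. Then $t_1\geq\tau/4$, $\frac34r^2\leq t_1-\bar t\leq r^2$, and
\[
\frac{|x-b|^2}{4(t_1-\bar t)}\geq\frac{|x-a|^2}{8r^2}-\frac1{16}.
\]
At the time $\bar t$ we therefore have $E_{b,t_1}\leq CG_{b,t_1}\leq C\varepsilon_0$. By \eqref{eq:H} and the monotonicity of $H$, the function $I_{b,t_1}$ is small at all later times. Explicitly,
\begin{equation}\label{eq:small}
(t_1-t)^{2\beta-N/2}\int u(x,t)^2e^{-\frac{|x-b|^2}{4(t_1-t)}}\dd x\leq\varepsilon_1\qquad(\bar t\leq t<t_1),
\end{equation}
where $\varepsilon_1=C(\varepsilon_0+e^{-s_*/4})^{2/(p+1)}$.

We may assume that $\overline B_{\eta/2}(a)$ meets $\overline\Omega$. Fix $t'\in[t_0-\eta^2/4,t_0)$ and set
\[
K_\varrho=(\overline\Omega\cap\overline B_\varrho(a))\times[t_0-\varrho^2,t']\qquad(\eta/2\leq\varrho\leq\eta).
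\]
Let the maximum of $(\eta-\varrho)^{2\beta}|u(x,t)|$ over all such $\varrho$ and all $(x,t)\in K_\varrho$ be attained at $(\varrho_1,b,t_1)$. It suffices to prove that this maximum is at most $2^{2\beta}$, since we can then take $\varrho=\eta/2$ and let $t'\uparrow t_0$.

Suppose that it is larger, and define $\lambda$ by $|u(b,t_1)|=\lambda^{-2\beta}$. Then $\lambda<(\eta-\varrho_1)/2$. By maximality, $|u|\leq(2/\lambda)^{2\beta}$ on $K_{\varrho_1+\lambda}$. Thus
\[
V(z,\vartheta)=\lambda^{2\beta}|u(b+\lambda z,t_1+\lambda^2\vartheta)|
\]
satisfies $V(0,0)=1$ and $V\leq2^{2\beta}$ on $B_1\times[-1,0]$. By Kato's inequality and the Dirichlet condition, $V$ is a continuous weak subsolution of $V_\vartheta-\Delta V=4V$ in the whole cylinder. The local maximum estimate for subsolutions gives $1\leq C\int_{-1}^0\int_{B_1}V^2\dd z\dd\vartheta$. For $\vartheta_0\in(0,1)$, we use the pointwise bound when $\vartheta>-\vartheta_0$ and \eqref{eq:small} when $\vartheta\leq-\vartheta_0$. This yields
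\[
1\leq C\vartheta_0+C(\vartheta_0)\varepsilon_1.
\]
Choosing first $\vartheta_0$ and then $\varepsilon_0$ and $s_*$, we reach a contradiction.
\end{proof}

\section{Exclusion of boundary blow-up}
We call $(u_n,a_n,t_n,s_n)$ an \emph{almost stationary sequence} if each $u_n$ is a solution satisfying \eqref{eq:level}, $(a_n,t_n)$ is a center for $u_n$ with $a_n\in\partial\Omega$ and $t_n\geq\tau$, and
\begin{equation}\label{eq:stationary}
s_n\to\infty,\qquad\int_{s_n}^{s_n+2}D_n\dd s\to0.
\end{equation}
Here $w_n,D_n,I_n,\dots$ refer to $u_n$ and $(a_n,t_n)$. For each $n$ we rotate the coordinates so that $\nu(a_n)=-e_N$, and we write $\Pi=\{y_N=0\}$. We first identify the limit of such a sequence and then study the density of its energy.

\begin{lemma}\label{lem:limit}
Along a subsequence of any almost stationary sequence, there are $\sigma_n\in[s_n,s_n+1]$ and a Radon measure $\mu$, with $\supp\mu\subset\Pi$ and $\int\omega\dd\mu\leq C$, such that the following hold for $v_n=w_n(\cdot,\sigma_n)$.
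\begin{enumerate}
\item[(i)] If $\psi$ is continuous and $\psi/\omega\to0$ at infinity, then
\[
\int\psi|\nabla v_n|^2\dd y\to\int\psi\dd\mu,\quad
\int\psi|v_n|^{p+1}\dd y\to\int\psi\dd\mu,\quad
\int\psi v_n^2\dd y\to0.
\]
\item[(ii)] $I_n\to0$ uniformly on $[s_n,s_n+2]$.
\item[(iii)] There is a positive semidefinite matrix-valued measure $(A_{ij})$ with trace $\mu$ such that
\begin{equation}\label{eq:tangent}
\int\Big(\diver Y-\frac{y\cdot Y}2\Big)\rho\dd\mu=(N-m)\sum_{i,j}\int\partial_iY_j\,\rho\dd A_{ij}
\end{equation}
for every $Y\in C_c^1(\R^N,\R^N)$ with $Y_N=0$ on $\Pi$.
\end{enumerate}
\end{lemma}
\begin{proof}
By \eqref{eq:integrals}, \eqref{eq:stationary} and Chebyshev's inequality, we can choose $\sigma_n\in[s_n,s_n+1]$ with
\begin{equation}\label{eq:slice}
D_n(\sigma_n)\to0,\qquad W_n(\sigma_n)\leq C.
\end{equation}
In every fixed ball and for large $n$, the domain $\Omega^n=e^{\sigma_n/2}(\Omega-a_n)$ is the region above a graph over $\Pi$, and these graphs tend to zero in $C^1$. The functions $v_n$ are bounded in $H^1_{\rm loc}(\R^N)\cap L^{p+1}_{\rm loc}(\R^N)$. By Lemma \ref{lem:boundary}, the measures $(\partial_\nu v_n)^2\dd S$ on $\partial\Omega^n$ are locally bounded. Along a subsequence, $v_n\to v$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$, and
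\[
\partial_iv_n\partial_jv_n\dd y\rightharpoonup A_{ij},\qquad|v_n|^{p+1}\dd y\rightharpoonup\pi,\qquad(\partial_\nu v_n)^2\dd S\rightharpoonup\gamma\geq0
\]
as Radon measures. Put
\[
\mu=\sum_iA_{ii},\qquad\kappa=\frac12\mu+\frac\beta2v^2\dd y-\frac1{p+1}\pi.
\]
All these objects are supported in $\{y_N\geq0\}$. By \eqref{eq:slice}, the integrals of $\omega$ against $\mu$, $\pi$ and $(v^2+|\nabla v|^2)\dd y$ are bounded by $C$.

We pass to the limit in \eqref{eq:nehari} and \eqref{eq:pohozaev} at the time $\sigma_n$, for compactly supported $\phi$ and $Y$. The terms containing $\partial_sw_n$ tend to zero by \eqref{eq:slice}, and $\nu\to-e_N$ locally uniformly. Hence
\begin{gather}
\int\phi\rho\dd\pi=\int\phi\rho\dd\mu+\int(\beta v^2\phi+v\nabla v\cdot\nabla\phi)\rho\dd y,\label{eq:limN}\\
\int\Big(\diver Y-\frac{y\cdot Y}2\Big)\rho\dd\kappa-\sum_{i,j}\int\partial_iY_j\,\rho\dd A_{ij}=\frac12\int Y_N\rho\dd\gamma.\label{eq:limP}
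\end{gather}

Let $\chi\in C_c^1(\R^N)$ be nonnegative and equal to $1$ near the origin. Take $Y=\chi(y/R)e_N$ in \eqref{eq:limP}. The right-hand side is nonnegative, so letting $R\to\infty$ gives
\begin{equation}\label{eq:moment}
\int y_N\rho\dd\kappa\leq0.
\end{equation}
Next take $\phi=\chi(y/R)y_N$ in \eqref{eq:limN} and let $R\to\infty$. Since $\int v\,\partial_Nv\,\rho\dd y=\frac14\int y_Nv^2\rho\dd y$, we obtain
\[
\int y_N\rho\dd\pi=\int y_N\rho\dd\mu+\Big(\beta+\frac14\Big)\int y_Nv^2\rho\dd y.
\]
We use this to eliminate $\pi$ from \eqref{eq:moment}. As $\frac\beta2-\frac\beta{p+1}=\frac1{2(p+1)}$, the result is
\begin{equation}\label{eq:key}
\frac{p-1}{2(p+1)}\int y_N\rho\dd\mu+\frac1{4(p+1)}\int y_Nv^2\rho\dd y\leq0.
\end{equation}
Both terms are nonnegative. Therefore $v=0$ and $\supp\mu\subset\Pi$.

Now \eqref{eq:limN} gives $\pi=\mu$, and so $\kappa=\mu/(N-m)$ by \eqref{eq:m}. Assertion (iii) follows from \eqref{eq:limP}, because $\supp\gamma\subset\Pi$. Assertion (i) follows from the local convergence and the bound for $W_n(\sigma_n)$. In particular, $I_n(\sigma_n)\to0$. For $s\in[s_n,s_n+2]$ we have
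\[
|I_n(s)^{1/2}-I_n(\sigma_n)^{1/2}|\leq\int_{s_n}^{s_n+2}D_n^{1/2}\dd\sigma\to0,
\]
which proves (ii).
\end{proof}

\begin{remark}
The conclusion $v=0$ does not follow from the limiting equation alone. For $p>p_S$ with $(N-3)p<N+1$, the equation $-\Delta v=v^p$ has a positive solution in the half-space which is homogeneous of degree $-2\beta$ and vanishes on $\Pi\setminus\{0\}$; see \cite{BPV}. It has locally finite energy and is a time-independent solution of \eqref{eq:w}. It is ruled out by \eqref{eq:moment}, which the limit inherits from the classical solutions.
\end{remark}

\begin{lemma}\label{lem:density}
Let $\mu$ be the measure in Lemma \ref{lem:limit}. If $m<0$, then $\mu=0$. If $m\geq0$, then for every $z\in\supp\mu$ the limit
\[
\Theta(z)=\lim_{r\downarrow0}r^{-m}\mu(B_r(z))
\]
exists and satisfies $c\leq\Theta(z)<\infty$.
\end{lemma}
\begin{proof}
Fix $z\in\supp\mu$. We first show that
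\begin{equation}\label{eq:lower}
\ell^{-m}\int e^{-\frac{|y-z|^2}{8\ell^2}}\dd\mu\geq\frac{\varepsilon_0}2\qquad\text{if }0<\ell<\frac12\text{ and }\ell|z|\leq\frac18.
\end{equation}
Suppose that this fails for some such $\ell$. Put $r_n=e^{-\sigma_n/2}$ and consider the new center
\[
a_n'=a_n+r_nz,\qquad t_n'=t_n-(1-\ell^2)r_n^2.
\]
At the time $t_n-r_n^2$, the rescaled solution for this center is $\ell^{2\beta}v_n(z+\ell\,\cdot)$. The corresponding value of $G^*$ is
\[
\ell^{-m}\int\big(|\nabla v_n|^2+\ell^{-2}v_n^2+|v_n|^{p+1}\big)e^{-\frac{|y-z|^2}{8\ell^2}}\dd y.
\]
By Lemma \ref{lem:limit}(i), this is less than $\varepsilon_0$ for large $n$. Lemma \ref{lem:epsilon}, with $r=\ell r_n$, gives $|u_n(x,t)|\leq(8/(\ell r_n))^{2\beta}$ for
\[
|x-a_n'|\leq\frac{\ell r_n}4,\qquad t=t_n-(1-h)r_n^2,\qquad\frac{15}{16}\ell^2\leq h<\ell^2.
\]
For these $h$ and for $|y-z|<\ell/8$ we have $|\sqrt{1-h}\,y-z|\leq\ell/8+\ell^2|z|\leq\ell/4$. Hence there is an interval $L\subset(0,1)$ of positive length, independent of $n$, such that
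\begin{equation}\label{eq:later}
|w_n|\leq(8/\ell)^{2\beta}\quad\text{in }B_{\ell/8}(z)\times(\sigma_n+L).
\end{equation}
Choose a nonnegative $\phi\in C_c^1(B_{\ell/8}(z))$ with $\phi(z)>0$. By \eqref{eq:later} and Lemma \ref{lem:limit}(ii), the integral of $(w_n^2+|w_n|^{p+1})\phi\rho$ over $\R^N\times(\sigma_n+L)$ tends to zero. By \eqref{eq:nehari}, \eqref{eq:integrals} and Lemma \ref{lem:limit}(ii), so does the integral of $|\nabla w_n|^2\phi\rho$. Thus
\begin{equation}\label{eq:zero}
\int_{\sigma_n+L}\int\phi e(w_n)\rho\dd y\dd s\to0.
\end{equation}
On the other hand, \eqref{eq:energy}, the second inequality in \eqref{eq:geometry} and Lemma \ref{lem:boundary} give
\[
\Big|\frac{\mathrm d}{\mathrm ds}\int\phi e(w_n)\rho\dd y\Big|\leq C_\phi\Big(D_n+(D_nW_n)^{1/2}+e^{-s/2}W_n\Big).
\]
The integral of the right-hand side over $[s_n,s_n+2]$ tends to zero. Consequently, uniformly for $s\in\sigma_n+L$,
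\[
\int\phi e(w_n)\rho\dd y=\int\phi e(v_n)\rho\dd y+o(1)\to\frac1{N-m}\int\phi\rho\dd\mu>0.
\]
This contradicts \eqref{eq:zero} and proves \eqref{eq:lower}. If $m<0$, the left-hand side of \eqref{eq:lower} tends to zero with $\ell$, so $\supp\mu$ is empty.

Now let $m\geq0$. Take a nonincreasing $\psi\in C^1([0,\infty))$ which equals $1$ near $0$ and vanishes on $[1,\infty)$. For $0<r\leq1$ put $\xi=|y-z|/r$ and
\[
Y(y)=\psi(\xi)(y-z),\qquad\Psi(r)=\int\psi(\xi)\rho\dd\mu.
\]
Since $z\in\Pi$, this field is admissible in \eqref{eq:tangent}. We have $\diver Y=N\psi+\xi\psi'$, and the symmetric matrix $(\partial_iY_j)$ is bounded above by $\psi$ times the identity. With $\Lambda=(1+|z|)/2$, we obtain
\[
N\Psi-r\Psi'-\Lambda r\Psi\leq(N-m)\Psi.
\]
Thus $e^{\Lambda r}r^{-m}\Psi(r)$ is nondecreasing. Letting $\psi$ increase to the indicator function of $[0,1)$, we see that $e^{\Lambda r}r^{-m}\int_{B_r(z)}\rho\dd\mu$ is nondecreasing on $(0,1]$. As $\rho$ is continuous and positive, $\Theta(z)$ exists and is finite.

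It follows from this and $\int\omega\dd\mu<\infty$ that $\mu(B_R(z))\leq C_zR^m(1+R)^{N+1}$ for all $R>0$. By Fubini's theorem and dominated convergence, as $\ell\downarrow0$,
\[
\ell^{-m}\int e^{-\frac{|y-z|^2}{8\ell^2}}\dd\mu
=\int_0^\infty\frac{\mu(B_{\ell\xi}(z))}{\ell^m}\,\frac\xi4e^{-\xi^2/8}\dd\xi
\to\Theta(z)\int_0^\infty\frac{\xi^{m+1}}4e^{-\xi^2/8}\dd\xi.
\]
Hence \eqref{eq:lower} gives $\Theta(z)\geq c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
We claim that there is $S>s_*$ with the following property: for every solution satisfying \eqref{eq:level} and every center with $a\in\partial\Omega$ and $t_0\geq\tau$, there is $\bar s\in[s_*,S]$ with $G^*_{a,t_0}(\bar s)\leq\varepsilon_0$.

Otherwise there are solutions $u_n$ and such centers $(a_n,t_n)$ with $G_n^*>\varepsilon_0$ on $[s_*,3n]$. Divide $[n,3n]$ into $n$ intervals of length $2$. By \eqref{eq:integrals}, for large $n$ the integral of $D_n$ over one of them, say $[s_n,s_n+2]$, is at most $C/n$. This defines an almost stationary sequence. Let $\mu$ and $\sigma_n$ be given by Lemma \ref{lem:limit}.

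Since $p\notin\PN$, either $m<0$, or $m$ is positive and not an integer. In the first case $\mu=0$ by Lemma \ref{lem:density}. In the second case $\mu=0$ by Lemma \ref{lem:density} and Theorem \ref{thm:marstrand}. Lemma \ref{lem:limit}(i) with $\psi=\rho^{1/2}$ now gives $G_n^*(\sigma_n)\to0$. This contradiction proves the claim.

Put $\delta=e^{-S/2}/4$, and let $a\in\partial\Omega$ and $\tau\leq t_0<T$. By the claim, Lemma \ref{lem:epsilon} and the continuity of $u$ at the time $t_0$,
\[
|u(x,t_0)|\leq(2/\delta)^{2\beta}\qquad(|x-a|\leq\delta).
\]
Since $a$ and $t_0$ are arbitrary, the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By comparison with the equation $z'=z^p$, there is $\tau\in(0,1]$, depending only on $A$ and $p$, such that $T>2\tau$ and $|u|\leq2A$ for $0<t\leq2\tau$. Multiplying the equation by $u$, we bound $\int_0^\tau\int_\Omega|\nabla u|^2\dd x\dd t$ in terms of $\Omega,p,A$. As the energy is nonincreasing, there is $M=M(\Omega,p,A)\geq1$ with $J(u(t))\leq M$ for $t\geq\tau$. Theorem \ref{thm:estimate}, applied to $u(\cdot,\tau+\cdot)$, gives the required bound for $2\tau\leq t<T$. If $T<\infty$, the closed set $\mathcal B(u)$ therefore lies at distance at least $\delta$ from $\partial\Omega$.
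\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:elliptic}]
Apply Theorem \ref{thm:estimate} with $\tau=1$ to the global solution $u(x,t)=v(x)$.
\end{proof}

\section{The exceptional exponents}
For $p\in\PN$ the measure $\mu$ need not vanish, but Lemmas \ref{lem:limit} and \ref{lem:density} remain available.

\begin{proof}[Proof of Theorem \ref{thm:exceptional}]
After a shift in time, \eqref{eq:level} holds for some $M$, and we take $\tau=\min\{1,T\}$. The function $U$ is the rescaled solution for the center $(a,T)$. By \eqref{eq:integrals}, $(u,a,T,s_n)$ is almost stationary for every sequence $s_n\to\infty$. By Lemma \ref{lem:limit}(ii), every such sequence has a subsequence along which $I(s_n)\to0$. This proves (i).

Let $\mu$ and $v_n$ be associated with one of these sequences. If $\mu=0$, then $G^*(\sigma_n)\to0$, and Lemma \ref{lem:epsilon} contradicts $a\in\mathcal B(u)$. Thus $\mu(B_R)>0$ for some $R$. By Lemma \ref{lem:limit}(i),
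\[
\liminf_{n\to\infty}\int_{B_R}|v_n|^{p+1}\dd y>0,\qquad\int_{B_R}v_n^2\dd y\to0.
\]
Hence $\sup_{B_R}|v_n|\to\infty$, which proves (ii).

Finally, let $p=p_S$, so that $m=0$. We first show that every such measure $\mu$ is supported at the origin. By Lemma \ref{lem:density}, each point of $\supp\mu$ has mass at least $c$. Therefore $\supp\mu$ is discrete. For $z\in\supp\mu$, take $Y=\chi z$ in \eqref{eq:tangent}, where $\chi\in C_c^1(\R^N)$ equals $1$ near $z$ and its support contains no other point of $\supp\mu$. The derivatives of $Y$ vanish on $\supp\mu$, so $|z|^2\mu(\{z\})=0$. Thus $\supp\mu=\{0\}$, and $\mu(\{0\})=\int\omega\dd\mu\leq C$.

Fix $R$ with $2Ce^{-R^2/8}<\varepsilon_0$, where $C$ is the constant in the last bound. Suppose that $x_n\in\mathcal B(u)\setminus\{a\}$ and $x_n\to a$. Define $s_n$ by $|x_n-a|=Re^{-s_n/2}$ and apply Lemma \ref{lem:limit}. The points $z_n=e^{\sigma_n/2}(x_n-a)$ satisfy $R\leq|z_n|\leq2R$. With $\psi(y)=\max_{R\leq|z|\leq2R}e^{-|y-z|^2/8}$, we have
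\[
G^*_{x_n,T}(\sigma_n)=\int g(v_n)e^{-|y-z_n|^2/8}\dd y\leq\int g(v_n)\psi\dd y\to2\mu(\{0\})e^{-R^2/8}<\varepsilon_0.
\]
By Lemma \ref{lem:epsilon}, $x_n\notin\mathcal B(u)$ for large $n$ in the subsequence, a contradiction. Thus $a$ is isolated in $\mathcal B(u)$. The compact set $\mathcal B(u)\cap\partial\Omega$ consists of isolated points and is therefore finite.
\end{proof}

\end{document}
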